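\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\step}[2]{\medskip\noindent\textbf{\textit{Step #1}}: #2.}

\title{Absence of first-order phase transitions for Coulomb gases confined to a hyperplane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study charges in $\R^d$, $d\geq2$, that lie in a uniform neutralizing background and interact through $|x|^{-s}$ with $d-1\leq s<d$. The endpoint $s=d-1$ is a Coulomb gas confined to a hyperplane; for $d=2$ it is the two-dimensional electron gas. We prove that the free energy is a continuously differentiable function of the density at every temperature $T\geq0$, for classical particles, bosons and fermions. Consequently the classical gas has no latent heat at any temperature, and the ground state energy of the two-dimensional electron gas has no kink at any density. This confirms a prediction of Jamei, Kivelson and Spivak. The proof rests on a competition between Coulomb energy and bulk free energy at a mesoscopic scale.
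\end{abstract}

\section{Introduction}

Consider $N$ identical charges at positions $X_N=(x_1,\dots,x_N)$ in a large box of $\R^d$. They lie in a uniform background of the opposite sign and repel each other through
\begin{equation}
g(x)=|x|^{-s},\qquad 0<s<d .
\end{equation}
The exponent $s=d-2$ gives the Coulomb gas of $\R^d$. The exponent $s=d-1$ gives the Coulomb gas of $\R^{d+1}$ confined to a hyperplane, which for $d=2$ describes electrons on liquid helium or at a semiconductor interface. We write $f(\rho,T)$ for the free energy per unit volume at density $\rho$ and temperature $T$.

At weak coupling, the local part of the free energy is the entropy of an ideal gas. Padilla-Garza \cite{PG} used the different scalings of this entropy and of the Coulomb energy to find the mesoscopic length at which they compete, and proved large deviations principles on both sides of it.

At coupling of order one, the entropy has to be replaced by $f$ itself, and much less is known. The existence of $f$ in the three-dimensional Coulomb case is due to Lieb and Narnhofer \cite{LN}. For classical gases, a variational formula was obtained in \cite{LS}, and a rate of convergence in the Coulomb case in \cite{AS}. Scaling shows that $f$ is locally Lipschitz. Further regularity has been out of reach at low temperature, and it appears as a hypothesis in the theory of fluctuations; see the ``no phase transition'' assumption of \cite{Serfaty}. We refer to \cite{Lewin} for a survey. The background prevents macroscopic phase separation, so $f$ need not be convex in $\rho$. A first-order transition in the density would show up as a kink of $f$, that is, as a jump of the pressure.

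These gases are expected to crystallize at strong coupling \cite{Wigner}, and for $d=2$, $s=1$ this has been observed \cite{GA}. Early simulations of the classical gas reported a latent heat \cite{KVL}. For the quantum ground state, the transition is usually located at the crossing of the energy curves of a fluid and a crystal \cite{TC,DN}, which would be a kink. Spivak and Kivelson \cite{SK} and Jamei, Kivelson and Spivak \cite{JKS} argued that a direct first-order transition is impossible, because a mesoscopic mixture of the two phases would do better than either of them.

In this paper we prove that there is no kink. We start from the microscopic Hamiltonian and make no assumption on the phases.

The mechanism is that of \cite{JKS}. Suppose that two phases have the same density and free energy, but pressures $p_+>p_-$. Arrange them in alternating layers of width $L$, and let the first expand by a length $a$ at the expense of the second. The layers become charged, like the plates of a capacitor. Per unit area of interface, the free energy changes by
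\begin{equation}\label{heuristic}
\tau-(p_+-p_-)a+\frac{Ca^2}{m},
\end{equation}
where $\tau$ is the cost of the interface and $m$ is the capacitance. One has $m\asymp\log L$ if $s=d-1$, and $m\asymp L^{s-d+1}$ if $s>d-1$. If $\tau=o(m)$, then \eqref{heuristic} can be made negative, which is a contradiction.

The main difficulty is to prove that $\tau=o(m)$. Cutting an equilibrium state separates charges from their screening clouds, and no decay of correlations is known at strong coupling. We show that the cost of a cut in a random direction is controlled by the variance of the electric potential, and that this variance is bounded uniformly in the volume, at every density and temperature. At $s=d-1$ these two estimates have exactly matching exponents.

The closest rigorous work that we know is that of Biskup, Chayes and Kivelson \cite{BCK}. They proved the absence of spontaneous magnetization for Ising models with a repulsive tail $|x|^{-s}$, $d<s\leq d+1$, also by mixing the putative phases. There the interaction is summable and the spins are bounded, so neither screening nor deformation of the phases enters. The rounding of first-order transitions by disorder \cite{AW} is a result of a similar kind with a different cause. Our tiling by independent blocks follows Lewin, Lieb and Seiringer \cite{LLS}. Bounds on the potential of classical gases by a maximum principle go back to an argument of Lieb; see \cite{RS,Lewin,Thoma}. We use an averaged form of that principle, which also applies to quantum particles.

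\section{Main definitions and statement of main results}

Throughout the paper,
\begin{equation}
d\geq2,\qquad d-1\leq s<d,\qquad \alpha=d-s\in(0,1].
\end{equation}
With $\widehat\phi(\xi)=\int\phi(x)e^{-i\xi\cdot x}dx$, we have $\widehat g(\xi)=c_s|\xi|^{-\alpha}$ for some $c_s>0$.

\begin{definition}
On the torus $\T_\ell=\R^d/\ell\Z^d$, let
\begin{equation}
g_\ell(x)=\ell^{-d}\sum_{\xi\in\frac{2\pi}{\ell}\Z^d\setminus\{0\}}\widehat g(\xi)e^{i\xi\cdot x},
\qquad
W_N(X_N)=\sum_{i<j}g_\ell(x_i-x_j).
\end{equation}
Omitting $\xi=0$ accounts for the background.
\end{definition}

\begin{definition}
For $T>0$, the free energy of classical particles is
\begin{equation}
F(N,\ell)=-T\log\Big(\frac1{N!}\int_{\T_\ell^N}e^{-W_N/T}dX_N\Big).
\end{equation}
For bosons or fermions with $q$ spin states it is
\begin{equation}
F(N,\ell)=-T\log\Tr e^{-H_N/T},\qquad H_N=-\sum_i\Delta_{x_i}+W_N .
\end{equation}
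Here $H_N$ is the form sum on the symmetric or antisymmetric $N$-th tensor power of $L^2(\T_\ell;\mathbf C^q)$. For $T=0$, $F(N,\ell)$ is the minimum of $W_N$, or the lowest eigenvalue of $H_N$.
\end{definition}

\begin{definition}
The equilibrium state $\Gamma_{N,\ell}$ is the Gibbs state if $T>0$. If $T=0$, it is the uniform mixture of the translates of a minimizer of $W_N$, or the normalized projection on the ground space of $H_N$. Let $W$ and $K$ be its mean interaction energy and kinetic energy, with $K=0$ for classical particles. Its pressure is
\begin{equation}\label{pressure}
p(N,\ell)=\frac{1}{\ell^d}\times
\begin{cases}
\frac sd W+NT&\text{for classical particles},\\[2pt]
\frac sd W+\frac2dK&\text{for bosons and fermions}.
\end{cases}
\end{equation}
\end{definition}

\begin{theorem}\label{main}
Let $d\geq2$, $d-1\leq s<d$ and $T\geq0$. The following holds for classical particles, bosons and fermions.
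\begin{itemize}
\item For every $\rho>0$, $\ell^{-d}F(N,\ell)$ has a limit $f(\rho,T)$ as $\ell\to\infty$ and $N\ell^{-d}\to\rho$.
\item The function $\rho\mapsto f(\rho,T)$ is continuously differentiable on $(0,\infty)$. In the same limit, $p(N,\ell)$ converges to $P(\rho,T)=\rho\,\partial_\rho f-f$.
\item Given $0<\rho_0<\rho_1$ and $T_0>0$, there is $C$ such that, for $T\leq T_0$ and distinct $\rho,\rho'\in[\rho_0,\rho_1]$,
\begin{equation}\label{modulus}
|P(\rho,T)-P(\rho',T)|\leq\frac{C}{\sqrt{\log\left(2+|\rho-\rho'|^{-1}\right)}} .
\end{equation}
\end{itemize}
\end{theorem}

The classical gas and the quantum ground state each depend on a single coupling constant. In these cases the theorem gives more.

\begin{corollary}\label{cor}
Let $d\geq2$ and $d-1\leq s<d$.
\begin{itemize}
\item For classical particles, $f$ is $C^1$ in $(\rho,T)\in(0,\infty)^2$. Thus the energy and the entropy are continuous, and there is no latent heat. Moreover, let $\phi(\beta)=\beta f(1,1/\beta)$. For all $\beta,\delta>0$ there is $c>0$ such that the Gibbs measure with $\ell^d=N$ and $T=1/\beta$ satisfies, for large $N$,
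\begin{equation}\label{concentration}
\PP\left(|N^{-1}W_N-\phi'(\beta)|>\delta\right)\leq e^{-cN}.
\end{equation}
\item For bosons and fermions at $T=0$, with $s\neq2$, the kinetic and interaction energies per unit volume converge separately, and their limits are continuous in $\rho$. This includes the electron gas $d=2$, $s=1$.
\end{itemize}
\end{corollary}

\begin{remark}
We do not prove that a phase transition exists, and we do not describe the intermediate phases proposed in \cite{SK,JKS}. Transitions at which $f$ is $C^1$ remain possible. For quantum particles at $T>0$ we only control the derivative in $\rho$. The argument says nothing for $s<d-1$, where the capacitance in \eqref{heuristic} is bounded. In particular it does not apply to the unconfined three-dimensional Coulomb gas, which is believed to freeze by a first-order transition.
\end{remark}

\begin{remark}
Estimate \eqref{modulus} allows the pressure to change by $\eta$ over a range of densities of width $\exp(-C\eta^{-2})$. The theorem is therefore compatible with simulations that see a weak first-order transition.
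\end{remark}

\section{Additional definitions}

From now on $T\leq T_0$, the side $\ell$ is large, and $\rho=N\ell^{-d}\in[\rho_0,\rho_1]$ unless we say otherwise. Constants $C,c>0$ may depend on $d,s,q,T_0,\rho_0,\rho_1$. Since the interval of densities is arbitrary, we enlarge it when needed. If $T=0$, all entropy terms are to be omitted. We write $B_r=B(0,r)$ and identify $\T_\ell$ with the cell $[-\ell/2,\ell/2)^d$. Sums over $R$ run over powers of $2$. The symbols $\PP$ and $\E$ refer to the law of the positions in $\Gamma_{N,\ell}$, which is translation invariant.

\begin{definition}
A state $\Gamma$ is a point process, or a density operator on Fock space that commutes with the particle number. The number of particles is always bounded. The entropy is $S(\Gamma)=-\sum_n\frac1{n!}\int j_n\log j_n$ for a point process with Janossy densities $j_n$, and $S(\Gamma)=-\Tr\Gamma\log\Gamma$ for a density operator. If $\Gamma$ has compact support in $\R^d$, kinetic energy $K(\Gamma)$, and one- and two-point densities $\rho^{(1)},\rho^{(2)}$, we set
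\begin{equation}
\mathcal G(\Gamma)=K(\Gamma)-TS(\Gamma)+\frac12\iint g(x-y)\,d\big(\rho^{(2)}-\rho^{(1)}\otimes\rho^{(1)}\big).
\end{equation}
\end{definition}

With these conventions, $\Gamma_{N,\ell}$ minimizes $K+W-TS$ among $N$-particle states on $\T_\ell$, and the minimum is $F(N,\ell)$.

\begin{definition}
Let $0\leq\theta\leq1$, with $\sqrt\theta$ Lipschitz. For classical particles, the localized state $\Gamma_\theta$ keeps each particle $x$ independently with probability $\theta(x)$. For quantum particles, it is the state whose $k$-particle density matrices are those of $\Gamma$ multiplied on both sides by $(\sqrt\theta)^{\otimes k}$; see \cite[Appendix A]{HLS}. In both cases $\rho^{(1)}$ is multiplied by $\theta$, and $\rho^{(2)}$ by $\theta\otimes\theta$.
\end{definition}

\begin{definition}
The periodic configuration and its potentials are
\begin{equation}
X=\sum_{i}\sum_{z\in\ell\Z^d}\delta_{x_i+z},\qquad h=\sum_ig_\ell(\cdot-x_i),\qquad h^{(i)}=\sum_{j\neq i}g_\ell(x_i-x_j).
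\end{equation}
For $t>0$, let $\lambda_t$ be the probability density proportional to $(t^2+|x|^2)^{-(d+\alpha)/2}$. We set
\begin{equation}
h_t=\lambda_t*h,\qquad k_t(x)=(t^2+|x|^2)^{-s/2},\qquad Z=\int(1+|x|)^{-s-2}dX(x).
\end{equation}
\end{definition}

The density $\lambda_t$ is the Poisson kernel of \cite{CS}, and $\lambda_t*g=k_t$. For $s=d-1$, $h_t$ is simply the electric potential at height $t$ above the hyperplane.

\begin{definition}
The truncated pair correlation $\nu$ is the signed measure on $\R^d$ given by
\begin{equation}
\E\iint_{x\neq y}\psi(x,y)\,dX(x)dX(y)-\rho^2\iint\psi=\iint\psi(x,x+u)\,dx\,d\nu(u).
\end{equation}
Its average over rotations is $\overline\nu$. The structure factor is
\begin{equation}
\Sigma=\sum_{\xi\in\frac{2\pi}\ell\Z^d\setminus\{0\}}\ell^{-2d}\,\E\Big|\sum_je^{i\xi\cdot x_j}\Big|^2\delta_\xi .
\end{equation}
\end{definition}

Expanding in Fourier series gives, for test functions $\kappa$,
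\begin{equation}\label{spectral}
\operatorname{Var}\int\kappa\,dX=\int|\widehat\kappa|^2d\Sigma,\qquad
\int\kappa\,d\nu+\rho\,\kappa(0)=\int\widehat\kappa\,d\Sigma .
\end{equation}

\section{Preliminary results}

We begin with some facts about the kernel. Write $g=g\varphi+g(1-\varphi)$, with $\varphi$ a smooth cutoff equal to $1$ near $0$. The Fourier transform of the second term decays rapidly at infinity. By Poisson summation and scaling, it follows that on the cell
\begin{equation}\label{ewald}
|g_\ell-g|\leq C\ell^{-s},\qquad|\nabla(g_\ell-g)|\leq C\ell^{-s-1}.
\end{equation}
For the same reason, the periodization of $g\varphi(\cdot/R)$, minus its mean, differs from $g_\ell$ by a smooth function that tends uniformly to $0$ as $R\to\infty$. Hence
\begin{equation}\label{energydensity}
e:=\lim_{R\to\infty}\frac12\int g\,\varphi(\cdot/R)\,d\nu=\ell^{-d}W+O(\ell^{-s}),
\end{equation}
where the error is the interaction of a particle with its own images.

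\begin{lemma}\label{kernel}
Fix $t>0$. With constants that depend on $t$, and on the density only through an upper bound,
\begin{align}
&\sum_i|\nabla_{x_i}h_t(0)|^2\leq CZ,\qquad Z\leq C\,\lambda_t*X(0),\label{gradh}\\
&h\geq h_t-C,\qquad h^{(i)}\geq h_t(x_i)-C,\label{minorant}\\
&W_N\geq c\sum_{i<j}g(x_i-x_j)\one_{|x_i-x_j|\leq1}-CN.\label{stability}
\end{align}
\end{lemma}

\begin{proof}
The function $g-k_t$ is positive. It is $O(|x|^{-s-2})$ at infinity, hence integrable. Comparing Fourier coefficients gives
\begin{equation}\label{split}
g_\ell=\lambda_t*g_\ell+\sum_{z\in\ell\Z^d}(g-k_t)(\cdot+z)-\ell^{-d}\int(g-k_t).
\end{equation}
Together with \eqref{ewald}, this shows that $\lambda_t*g_\ell$ is bounded and has gradient $O((1+|x|)^{-s-1})$ on the cell. The first bound in \eqref{gradh} follows. The second holds because $s+2\geq d+\alpha$. Summing \eqref{split} over particles gives \eqref{minorant}. Summing it over pairs gives \eqref{stability}, since $k_t$ is a mixture of Gaussians and so $\lambda_t*g_\ell$ has nonnegative Fourier coefficients.
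\end{proof}

Next we recall three standard properties of the entropy.

\begin{lemma}\label{entropy}
\begin{itemize}
\item[1.] Let $\Gamma$ be supported in an open set $\Omega\subset\T_\ell$, with mean particle number $n$. Then $S(\Gamma)\leq\eta K(\Gamma)+C_\eta(n+|\Omega|)$ for every $\eta>0$.
\item[2.] If finitely many $\theta_j$ satisfy $\sum_j\theta_j=1$, then $S(\Gamma)\leq\sum_jS(\Gamma_{\theta_j})$.
\item[3.] If $\Gamma'$ is the $(N-1)$-particle marginal of an $N$-particle state $\Gamma$, then $S(\Gamma')\geq\frac{N-1}NS(\Gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
Item 1 is the Gibbs variational principle for the ideal gas of fugacity $1/2$. In the quantum case we also use $\Tr e^{\eta\Delta_\Omega}\leq C_\eta|\Omega|$ for the Dirichlet Laplacian.

For item 2, the isometry $\psi\mapsto(\sqrt{\theta_j}\psi)_j$ turns $\Gamma$ into a state on a tensor product of Fock spaces, with the same entropy and with marginals $\Gamma_{\theta_j}$. Now apply subadditivity. For classical particles, give each particle $x$ the color $j$ with probability $\theta_j(x)$. This does not decrease the entropy, and subadditivity applies again.

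By strong subadditivity \cite{LR}, the entropy of $k$ labelled particles is concave in $k$. This gives item 3. The classical term $-\log N!$ only helps, because $\frac{N-1}N\log N!\geq\log(N-1)!$.
\end{proof}

The next proposition contains all that we need to know about equilibrium states. It is proved in Section \ref{sec:apriori}.

\begin{proposition}\label{apriori}
The state $\Gamma_{N,\ell}$ satisfies
\begin{align}
&|F(N+1,\ell)-F(N,\ell)|\leq C,\qquad K+|W|+|TS|\leq C\ell^d,\label{basic}\\
&\int_{B_r}g\,d|\nu|\leq Cr^{\alpha}\quad\text{for }r\geq1,\label{pairs}\\
&\int_{B_1}|\xi|^{-2\alpha}d\Sigma(\xi)\leq C,\qquad\sup_\xi\Sigma(B(\xi,1))\leq C.\label{infrared}
\end{align}
\end{proposition}

\begin{remark}
A bound on the energy would give \eqref{infrared} only with $|\xi|^{-\alpha}$ in place of $|\xi|^{-2\alpha}$. Since $|\widehat{\one_{B_R}}(\xi)|^2\leq CR^{2d}(1+R|\xi|)^{-d-1}$, estimate \eqref{infrared} implies $\sum_{R\geq1}R^{-2s}\operatorname{Var}X(B_R)\leq C$. For $d=2$ and $s=1$, every infinite-volume limit of the particle positions is therefore hyperuniform.
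\end{remark}

Finally, dilating $\Gamma_{N,\ell}$ by a factor $t\in[\frac12,2]$ multiplies $W$ by $t^{-s}$ and $K$ by $t^{-2}$. It adds $Nd\log t$ to the classical entropy and preserves the quantum entropy. By the variational principle and \eqref{basic},
\begin{equation}\label{dilation}
F(N,t\ell)\leq F(N,\ell)-p(N,\ell)\,\ell^d(t^d-1)+C\ell^d(t-1)^2 .
\end{equation}

\section{Proof of Theorem \ref{main}}

We first fix the profile of the charge in the capacitor. Let $L$ be a large power of $2$. Let $b\in C_c^\infty((1,2))$ be nonnegative with integral $1$, and set
\begin{equation}
\sigma(y)=\sum_{R\in\mathcal R}R^{-\alpha}b(y/R),\qquad m=\int\sigma .
\end{equation}
Here $\mathcal R$ is the set of powers of $2$ in $[\sqrt L,L/4]$ if $\alpha=1$, and $\mathcal R=\{L/4\}$ if $\alpha<1$. Thus $m\asymp\log L$ in the first case and $m\asymp L^{1-\alpha}$ in the second. For $|\epsilon|\leq1$ and $y\in[0,L]$, let
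\begin{equation}\label{profile}
n_\epsilon(y)=1-\epsilon\sigma(y)+\mu(y)+\mu(L-y).
\end{equation}
The function $\mu$ is fixed, bounded, supported in $[0,2]$ and of integral zero. It is specified in Section \ref{sec:block}.

The following lemma says that a piece of the equilibrium state can be cut out and stretched by the length $\epsilon m$ at the expected cost. It is proved in Section \ref{sec:block}.

\begin{lemma}\label{block}
For each $(N,\ell)$ there are numbers $v_R\geq0$, with $\sum_{R\geq2}v_R\leq C$, such that the following holds. Let $L\geq L_0$, $|\epsilon|\leq1$ and $\ell\geq\ell_0(L)$. Then there is a state $\Gamma$, compactly supported in $(0,L)^d$, with density $\rho\,n_\epsilon(y_1)\prod_{j\geq2}n_0(y_j)$ and
\begin{equation}\label{blockeq}
\frac{\mathcal G(\Gamma)}{L^{d-1}}\leq(L-\epsilon m)\frac{F(N,\ell)}{\ell^d}-\epsilon m\,p(N,\ell)+C\big(\Lambda(L)+mL^{-\alpha/4}\big),
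\end{equation}
where
\begin{equation}
\Lambda(L)=1+\sum_{R\geq2}v_R\,R^{-\alpha}\min(R,L).
\end{equation}
\end{lemma}

We call $\Gamma$ a block with parameters $(N,\ell,\epsilon)$. Let $\overline f(\rho)$ be the upper limit of $\ell^{-d}F(N,\ell)$ as $\ell\to\infty$ and $N\ell^{-d}\to\rho$. By \eqref{basic}, $\overline f$ is finite and locally Lipschitz.

\begin{lemma}\label{glue}
Let $\Gamma_\pm$ be blocks with parameters $(N_\pm,\ell_\pm,\pm\epsilon)$, and let $\rho_\pm=N_\pm\ell_\pm^{-d}$. Then, for some $\overline\rho$ between $\rho_-$ and $\rho_+$,
\begin{equation}\label{glueeq}
2L\,\overline f(\overline\rho)\leq\frac{\mathcal G(\Gamma_+)+\mathcal G(\Gamma_-)}{L^{d-1}}+C\big(1+\epsilon^2m+L^2|\rho_+-\rho_-|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Reflect $\Gamma_-$ in $\{y_1=0\}$, so that the two blocks occupy $[-L,L]\times[0,L]^{d-1}$. Tile a torus of side $\ell'=2Lk$ with independent copies of this pair. The resulting state has a periodic density $n$ with mean
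\begin{equation}
\overline\rho=\frac{(L-\epsilon m)\rho_++(L+\epsilon m)\rho_-}{2L}.
\end{equation}
The blocks have disjoint supports and commute with the particle number. Hence kinetic energies and entropies add, and the two-point density factorizes between different blocks. By \eqref{ewald}, the free energy per unit volume converges, as $k\to\infty$, to
\begin{equation}\label{trial}
\frac{\mathcal G(\Gamma_+)+\mathcal G(\Gamma_-)}{2L^d}+\mathcal D(n),\qquad
\mathcal D(n)=\frac{c_s}2\sum_{\xi\neq0}|\xi|^{-\alpha}|n^\xi|^2,
\end{equation}
where $n=\sum_\xi n^\xi e^{i\xi\cdot y}$.

\step{1}{Comparison with $\overline f$}
Let $\pi_j$ be the probability that the tiled state has $j$ particles. Its free energy is at least
\begin{equation}
\sum_j\pi_jF(j,\ell')+T\sum_j\pi_j\log\pi_j .
\end{equation}
The ratio $j/\ell'^d$ is bounded independently of $k$, so the second sum is $O(\log\ell')$. For the same reason, \eqref{stability} and Lemma \ref{entropy} bound $F(j,\ell')/\ell'^d$ from below independently of $k$. By the law of large numbers, $j/\ell'^d\to\overline\rho$ in probability. With \eqref{basic}, we conclude that \eqref{trial} bounds $\limsup_k\ell'^{-d}F(N',\ell')$ whenever $N'/\ell'^d\to\overline\rho$. Sides that are not multiples of $2L$ are reached by \eqref{dilation} with $t\to1$. Therefore \eqref{trial} is at least $\overline f(\overline\rho)$.

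\step{2}{The energy of the mean density}
We use that $\sqrt{\mathcal D}$ is a seminorm. Replacing $\rho_-$ by $\rho_+$ changes $n$ by a $2L$-periodic function of size $C|\rho_+-\rho_-|$, on which $\mathcal D\leq CL^\alpha|\rho_+-\rho_-|^2$. After this replacement, telescoping the product over the coordinates gives
\begin{equation}
n/\rho_+=1-\epsilon\widetilde\sigma(y_1)+\sum_{j=1}^d\partial_jM_j,\qquad\widetilde\sigma(y)=\sigma(y)-\sigma(-y)\ \text{ on }[-L,L].
\end{equation}
Since $\int\mu=0$, the periodic functions $M_j$ and $\partial_jM_j$ can be taken bounded and supported within distance $2$ of the faces of the blocks. The inequality $|\xi|^{-\alpha}\xi_j^2\leq1+\xi_j^2$ then gives $\mathcal D(\partial_jM_j)\leq C/L$.

Since $\widetilde\sigma$ is odd, its Fourier transform over one period is bounded by
\begin{equation}
C\sum_{R\in\mathcal R}R^{1-\alpha}\min\big(R|\xi|,(R|\xi|)^{-1}\big).
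\end{equation}
This is at most $C\min(1,|\xi|^{-1})$ if $\alpha=1$, and at most $CL^{-\alpha}|\xi|^{-1}$ if $\alpha<1$. Summing over $\xi\in\frac\pi L\Z\setminus\{0\}$ gives $\mathcal D(\widetilde\sigma)\leq Cm/L$ in both cases. This proves \eqref{glueeq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\leavevmode

\step{1}{Existence of the limit}
Apply Lemmas \ref{block} and \ref{glue} to two equal blocks with $\epsilon=0$. Since $\Lambda(L)\leq CL^{1-\alpha}$ and $m\leq L$, we get
\begin{equation}
\overline f(N\ell^{-d})\leq\ell^{-d}F(N,\ell)+CL^{-\alpha/4}\qquad\text{for }\ell\geq\ell_0(L).
\end{equation}
Take the lower limit as $\ell\to\infty$ and $N\ell^{-d}\to\rho$, and then let $L\to\infty$. This shows that the limit exists and that $f=\overline f$.

\step{2}{Nearby densities have nearby pressures}
Let $\delta$ be small. Take two sequences $(N_\pm,\ell_\pm)$ with $\ell_\pm\to\infty$. Assume that their densities converge to limits less than $\delta$ apart, and that their pressures converge to $p_\pm$. Let $\Lambda_\pm$ be the corresponding functions in Lemma \ref{block}. We claim that there is a power of two $L\in[\delta^{-1/4},\delta^{-1/2}]$ with
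\begin{equation}\label{goodscale}
\Lambda_+(L)+\Lambda_-(L)\leq\frac{Cm}{\log(1/\delta)} .
\end{equation}
If $\alpha=1$, then $\Lambda_\pm\leq C$ and any such $L$ works. If $\alpha<1$, summing over all powers of two $L$ gives
\begin{equation}
\sum_LL^{\alpha-1}\Lambda(L)\leq C+\sum_Rv_R\sum_L\min\big((R/L)^{1-\alpha},(L/R)^\alpha\big)\leq C,
\end{equation}
and the claim follows by the pigeonhole principle. Passing to a subsequence, we may assume that $L$ does not change along the sequences.

Insert \eqref{blockeq} in \eqref{glueeq} and pass to the limit. Since $f$ is locally Lipschitz, the bulk terms cancel up to $C\delta L\leq C$. Dividing by $m$, we are left with
\begin{equation}
\epsilon(p_+-p_-)\leq C\Big(\epsilon^2+\frac1{\log(1/\delta)}\Big).
\end{equation}
The choices $\epsilon=\pm(\log(1/\delta))^{-1/2}$ give
\begin{equation}\label{key}
|p_+-p_-|\leq C(\log(1/\delta))^{-1/2}.
\end{equation}

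\step{3}{Conclusion}
The pressures are bounded, by \eqref{basic}. If the two limiting densities coincide, then \eqref{key} holds for every small $\delta$. Hence $p(N,\ell)$ has a limit $P(\rho,T)$, and \eqref{key} gives \eqref{modulus}. Let $\mathsf f(v)=vf(1/v,T)$ be the free energy per particle. For $v'$ near $v$, \eqref{dilation} gives
\begin{equation}
\mathsf f(v')\leq\mathsf f(v)-P(1/v,T)(v'-v)+C(v'-v)^2 .
\end{equation}
Exchanging $v$ and $v'$, and using the continuity of $P$, we find $\mathsf f'(v)=-P(1/v,T)$. Thus $f(\cdot,T)$ is $C^1$ and $P=\rho\,\partial_\rho f-f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For classical particles, a change of variables gives
\begin{equation}
f(\rho,T)=\rho T\big(\log\rho+\phi(\rho^{s/d}/T)\big).
\end{equation}
By Theorem \ref{main}, $\phi$ is $C^1$ on $(0,\infty)$, so $f$ is $C^1$ in both variables. For $|t|<\beta$ we have $N^{-1}\log\E e^{tW_N}\to\phi(\beta)-\phi(\beta-t)=t\phi'(\beta)+o(t)$. Markov's inequality gives \eqref{concentration}. For quantum particles at $T=0$, both $\ell^{-d}(K+W)$ and $\ell^{-d}(2K+sW)$ converge to continuous functions of $\rho$. If $s\neq2$, they determine $\ell^{-d}K$ and $\ell^{-d}W$.
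\end{proof}

\section{Proof of Lemma \ref{block}}\label{sec:block}

We first turn \eqref{infrared} into a bound at each length scale. The average over rotations matters here. A crystal cut along a lattice plane can carry a charge on the cut, and the energy of that charge would be comparable to the gain in \eqref{heuristic}.

\begin{lemma}\label{scale}
There are numbers $v_R\geq0$, with $\sum_{R\geq2}v_R\leq C$, such that every smooth $\kappa$ supported in $\{R/2\leq|u|\leq2R\}$ satisfies
\begin{equation}
\Big|\int\kappa\,d\overline\nu\Big|\leq v_R\,R^{2-2\alpha}\,\|\kappa\|_*,\qquad\|\kappa\|_*=\sum_{j=2}^{2d}\|D^j\kappa\|_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\overline\kappa$ be the average of $\kappa$ over rotations. By \eqref{spectral}, the integral equals $\int\widehat{\overline\kappa}\,d\Sigma$. For $R|\xi|\leq1$ we use $|\widehat{\overline\kappa}|\leq\|\kappa\|_{L^1}\leq CR^2\|\kappa\|_*$. For $R|\xi|\geq1$, the Fourier transform of the uniform probability measure on a sphere of radius at least $R/2$ is $O((R|\xi|)^{-1/2})$. Applying this to the radial functions $\Delta\overline\kappa$ and $\Delta^d\overline\kappa$ gives
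\begin{equation}
|\widehat{\overline\kappa}(\xi)|\leq C\|\kappa\|_*\,|\xi|^{-2}(1+|\xi|)^{-d}(R|\xi|)^{-1/2}.
\end{equation}
Since $\alpha\leq1$, the desired inequality holds with
\begin{equation}
v_R=C\int\min\big((R|\xi|)^{2\alpha},(R|\xi|)^{-1/2}\big)\,|\xi|^{-2\alpha}(1+|\xi|)^{-d}\,d\Sigma(\xi).
\end{equation}
The sum of the minimum over $R$ is bounded uniformly in $\xi$. Hence $\sum_Rv_R\leq C$, by \eqref{infrared}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{block}]
We call an error \emph{admissible} if it is bounded by $CL^{d-1}(\Lambda(L)+mL^{-\alpha/4})$.

\step{1}{Construction}
Let $L_1=L-\epsilon m$, and $L_j=L$ for $j\geq2$. Fix $\theta_0\geq0$ with a smooth square root, vanishing on $(-\infty,-\frac14]$, and such that $\theta_0(t)+\theta_0(-t)=1$. Set
\begin{equation}
\theta(x)=\prod_j\theta_0(x_j)\theta_0(L_j-x_j),\qquad\Theta=\int\theta=(L-\epsilon m)L^{d-1}.
\end{equation}
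In this section $x_j$ denotes a coordinate of $x$. The translates of $\theta$ by $\prod_jL_j\Z$ sum to $1$. The support of $\theta$ lies in the interior of the box $Q=\prod_j[-\frac12,L_j+\frac12]$. Let $\mathcal N$ be the set of points of $Q$ within distance $3$ of $\partial Q$.

We deform $Q$ by $\Phi=\mathrm{id}+w^0+w^1$. The field $w^0$ compresses the edges. Fix a smooth $\vartheta$ with $-\frac12\leq\vartheta'\leq0$, equal to $\frac12$ on $(-\infty,-\frac12]$ and to $0$ on $[2,\infty)$, and put
\begin{equation}
w^0_j(x)=\vartheta(x_j)-\vartheta(L_j-x_j).
\end{equation}
The field $w^1(x)=(\zeta(x_1),0,\dots,0)$ stretches the bulk. It is defined by requiring that $t\mapsto t+\zeta(t)$ be the inverse of $y\mapsto y-\epsilon\int_0^y\sigma$.

Then $\Phi(Q)=[0,L]^d$, and $\Phi$ pushes $\theta\,dx$ forward to $n_\epsilon(y_1)\prod_{j\geq2}n_0(y_j)\,dy$. Here $1+\mu$ is, on $[0,2]$, the image of $\theta_0\one_{[-1/2,2]}$ under $t\mapsto t+\vartheta(t)$. This image has mass $2$, so $\int\mu=0$.

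On $Q$, for $1\leq j\leq2d$, we have
\begin{equation}\label{derivs}
|D^j\theta|+|D^jw^0|\leq C\one_{\mathcal N},\qquad|D^jw^1|\leq\omega^1 ,
\end{equation}
where $\omega^1(x)=C\sum_{R\in\mathcal R}R^{-\alpha}\one_{[R,2R]}(x_1+\zeta(x_1))$. Note that
\begin{equation}
\omega^1\leq CL^{-\alpha/2},\qquad\int\omega^1dx_1\leq Cm,
\end{equation}
and that $\omega^1$ vanishes within distance $\sqrt L$ of the two faces orthogonal to the first axis. For large $L$, the maps $\mathrm{id}+tw^0$ and $\mathrm{id}+w^0+tw^1$, $0\leq t\leq1$, are uniformly bi-Lipschitz.

Given a rotation $O$, localize $\Gamma_{N,\ell}$ with $\theta\circ O^{-1}$, rotate the result by $O^{-1}$, and transport it by $\Phi$. In the quantum case, transport means applying the unitary map $\psi\mapsto(\psi/\sqrt{\det D\Phi})\circ\Phi^{-1}$ to each particle. The resulting state $\Gamma^O$ has the required density for every $O$. It is enough to prove \eqref{blockeq} on average over $O$.

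\step{2}{Entropy and kinetic energy}
The cell of $\T_\ell$ contains the supports of $(1+O(L/\ell))\ell^d/\Theta$ rotated translates of $\theta$. Complete these to a partition of unity by one more function, supported in a set of volume $CL\ell^{d-1}$. By translation invariance and \eqref{basic}, the state localized by this last function has kinetic energy and mean particle number at most $CL\ell^{d-1}$. Items 1 and 2 of Lemma \ref{entropy} show that, before transport, $T$ times the entropy of our piece is at least
\begin{equation}
\Theta\,\ell^{-d}\,TS(\Gamma_{N,\ell})-CL^{d+1}/\ell .
\end{equation}
The last term is admissible for $\ell\geq\ell_0(L)$. For classical particles, transport increases the entropy by
\begin{equation}
\rho\int\theta\log\det D\Phi=\rho\,\epsilon mL^{d-1}+O\big(L^{d-1}(1+mL^{-\alpha/2})\big),
\end{equation}
because $\int\theta\,\zeta'=\epsilon mL^{d-1}$.

For quantum particles, transport preserves the entropy. The one-particle density matrix of $\Gamma_{N,\ell}$ is a mixture of plane waves. The image of $\sqrt\theta\,e^{i\xi\cdot x}$ has kinetic energy
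\begin{equation}
\int\theta\,|(D\Phi)^{-1}\xi|^2+\int\det D\Phi\,\Big|(D\Phi)^{-1}\nabla\sqrt{\theta/\det D\Phi}\Big|^2 ,
\end{equation}
where we used that $D\Phi$ is diagonal. The second integral is admissible. The average of $|(D\Phi)^{-1}\xi|^2$ over the direction of $\xi$ is $|\xi|^2\big(1-\frac2d\zeta'+O((\omega^1)^2+\one_{\mathcal N})\big)$. Up to an admissible error, the average of $K(\Gamma^O)$ is therefore
\begin{equation}
\ell^{-d}K\Big(\Theta-\frac2d\,\epsilon mL^{d-1}\Big).
\end{equation}

It remains to treat the interaction. Its average over $O$ is $\frac12\int\mathcal K_\Phi\,d\overline\nu$, where
\begin{equation}
\mathcal K_\Psi(u)=\int\theta(x)\theta(x+u)\,g\big(\Psi(x+u)-\Psi(x)\big)\,dx .
\end{equation}
By \eqref{pressure} and \eqref{energydensity}, the lemma will follow once we show that, up to an admissible error,
\begin{equation}\label{goal}
\frac12\int\mathcal K_\Phi\,d\overline\nu=e\Big(\Theta-\frac sd\,\epsilon mL^{d-1}\Big).
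\end{equation}
Fix a smooth radial dyadic partition of unity $1=\sum_{R\geq1}\varphi_R$. Here $\varphi_1$ is supported in $B_2$, and $\varphi_R$ in $\{R/2\leq|u|\leq2R\}$ for $R\geq2$.

\step{3}{The cost of the cut}
We have $\mathcal K_{\rm id}-\Theta g=(\gamma-\Theta)g$, with $\gamma(u)=\int\theta(x)\theta(x+u)\,dx$. The function $\gamma$ vanishes for $|u|\geq CL$. On $B_{2R}$ it satisfies
\begin{equation}
|\gamma-\Theta|\leq CL^{d-1}\min(R,L),\qquad|\nabla\gamma|\leq CL^{d-1}.
\end{equation}
For $j\geq2$ we can place at least one derivative on each factor $\theta$. This gives
\begin{equation}
\int_{B_{2R}}|D^j\gamma|\leq C\big|\{(x,y)\in\mathcal N^2:|x-y|\leq2R\}\big|\leq CL^{d-1}R^{d-1}.
\end{equation}
By the Leibniz rule, for $R\geq2$,
\begin{equation}\label{cutnorm}
\|\varphi_R(\gamma-\Theta)g\|_*\leq CL^{d-1}\min(R,L)\,R^{\alpha-2}.
\end{equation}
Apply Lemma \ref{scale} for $R\geq2$, and \eqref{pairs} for $R=1$. This shows that $\frac12\int\mathcal K_{\rm id}\,d\overline\nu-e\Theta$ is admissible.

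\step{4}{Deformation at long range}
Let $(\Psi_0,w,\omega)$ be either $(\mathrm{id},w^0,C\one_{\mathcal N})$ or $(\mathrm{id}+w^0,w^1,\omega^1)$, and let $\Psi_t=\Psi_0+tw$. For $R\geq2$,
\begin{equation}
\varphi_R(u)\big(\mathcal K_{\Psi_1}-\mathcal K_{\Psi_0}\big)(u)=\int_0^1\!\!\int\theta(x)\theta(x+u)J_t(x,x+u)\,dx\,dt,
\end{equation}
where
\begin{equation}
J_t(x,y)=\varphi_R(y-x)\,\nabla g\big(\Psi_t(y)-\Psi_t(x)\big)\cdot\big(w(y)-w(x)\big).
\end{equation}
Put $\overline\omega=\omega(x)+\omega(y)+\int_0^1\omega(x+r(y-x))\,dr$. The last factor of $J_t$ is at most $CR\,\overline\omega$. Its derivatives in one variable are at most $C\overline\omega$, and its mixed derivatives vanish. The product of the other two factors is $O(R^{-s-1})$, and it gains a factor $R^{-1}$ for each of the variables $x,y$ in which it is differentiated. Hence
\begin{equation}
|D_x^iD_y^jJ_t|\leq C\,\overline\omega\,R^{-s-\min(i,1)-\min(j,1)}.
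\end{equation}
With \eqref{derivs}, this gives for $2\leq j\leq2d$
\begin{equation}\label{mixed}
\big|D_xD_y^{j-1}\big(\theta(x)\theta(y)J_t\big)\big|\leq CR^{-s}\,\overline\omega\,\big(R^{-1}+\one_{\mathcal N}(x)\big)\big(R^{-1}+\one_{\mathcal N}(y)\big).
\end{equation}
For a smooth compactly supported $G$, an integration by parts gives
\begin{equation}
D_u^j\int G(x,x+u)\,dx=-\int(D_xD_y^{j-1}G)(x,x+u)\,dx.
\end{equation}
Integrating \eqref{mixed} over $x,y\in Q$ with $|x-y|\leq2R$, we obtain
\begin{equation}\label{defnorm}
\|\varphi_R(\mathcal K_{\Psi_1}-\mathcal K_{\Psi_0})\|_*\leq CR^{\alpha-2}\int_Q\omega+CL^{d-1}R^{\alpha-1}.
\end{equation}
The left side vanishes for $R\geq CL$.

For $w=w^0$, this is the same bound as \eqref{cutnorm}. On $B_2$ we have $|\mathcal K_{\mathrm{id}+w^0}-\mathcal K_{\rm id}|\leq CL^{d-1}g$. So the whole effect of $w^0$ is admissible.

For $w=w^1$, let $R_0$ be a power of two with $R_0\asymp L^{1/4}$. By \eqref{defnorm} and Lemma \ref{scale}, the scales $R>R_0$ contribute at most $CL^{d-1}(mR_0^{-\alpha}+\Lambda(L))$, which is admissible.

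\step{5}{Deformation at short range}
Let $|u|\leq2R_0$. A point $x$ contributes to $(\mathcal K_\Phi-\mathcal K_{\mathrm{id}+w^0})(u)$ only if the segment $[x,x+u]$ meets the support of $\omega^1$. Such an $x$ is far from the two faces orthogonal to the first axis. Those within distance $2R_0+3$ of another face contribute $O(g(u)\,mR_0L^{d-2})$. For the remaining $x$, the integrand is
\begin{equation}
\partial_1g(u)\big(\zeta(x_1+u_1)-\zeta(x_1)\big)+O\Big(g(u)L^{-\alpha/2}\int_0^1\omega^1(x+ru)\,dr\Big).
\end{equation}
Since $\int_\R(\zeta(t+u_1)-\zeta(t))\,dt=\epsilon m\,u_1$, it follows that
\begin{equation}
(\mathcal K_\Phi-\mathcal K_{\mathrm{id}+w^0})(u)=\epsilon mL^{d-1}u_1\partial_1g(u)+O\big(g(u)\,mL^{d-1-\alpha/2}\big).
\end{equation}
Multiply by $\frac12\sum_{R\leq R_0}\varphi_R$ and integrate against $\overline\nu$. By \eqref{pairs}, the error term contributes at most $CmL^{d-1-\alpha/2}R_0^\alpha$, which is admissible. The average of $u_1\partial_1g$ over rotations is $-\frac sdg$. Finally, $\|\varphi_Rg\|_*\leq CR^{\alpha-2}$, so Lemma \ref{scale} gives
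\begin{equation}
\frac12\sum_{R\leq R_0}\int\varphi_Rg\,d\overline\nu=e+O(R_0^{-\alpha}).
\end{equation}
This proves \eqref{goal}.
\end{proof}

\section{Proof of Proposition \ref{apriori}}\label{sec:apriori}

We write $F_N=F(N,\ell)$. If the potential were very negative somewhere, it would pay to add a particle there. If it were very positive, it would pay to remove one. The first lemma guarantees that there is room for the addition, and a particle available for the removal.

\begin{lemma}\label{maxprinciple}
Let $\eta$ be $\lambda_t$ or a smooth compactly supported probability density. Let $G$ be nondecreasing, and either continuous or a step function. Then
\begin{equation}
\E\big[G(\eta*h(0))\,(\eta*X(0)-\rho)\big]\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $u=\eta*h$ is smooth and periodic, and $(-\Delta)^{\alpha/2}u=c_s(\eta*X-\rho)$. For Lipschitz $G$,
\begin{equation}
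\int_{\T_\ell}G(u)(-\Delta)^{\alpha/2}u=c\int_{\T_\ell}\int_{\R^d}\frac{(G(u(x))-G(u(y)))(u(x)-u(y))}{|x-y|^{d+\alpha}}\,dy\,dx\geq0 .
\end{equation}
Take expectations and use translation invariance. The general case follows by dominated convergence, since $u$ is bounded for fixed $N$ and $\ell$.
\end{proof}

In the next lemma, $\nabla$ is the gradient in all $N$ positions.

\begin{lemma}\label{moves}
\begin{itemize}
\item[1.] Let $r\leq1$, and let $\chi\in C_c^\infty(B_r)$ be radial with $\int\chi^2=1$. Let $0\leq J\leq1$ be a symmetric Lipschitz function of $X_N$ that vanishes when some particle is in $B_r$. With $a=\E J^2$,
\begin{equation}\label{insert}
a\,(F_{N+1}-F_N+T\log a-C_\chi)\leq\E\big[J^2\,\chi^2*h(0)+|\nabla J|^2\big].
\end{equation}
\item[2.] Let $J_1$ be Lipschitz, symmetric in $x_2,\dots,x_N$, and zero unless $x_1\in B_2$. Define $J_i$ by exchanging $x_1$ and $x_i$, and assume that $\sum_iJ_i^2\leq1$. With $a=\E\sum_iJ_i^2$,
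\begin{equation}\label{delete}
a\,(F_{N-1}-F_N+T\log a-C)\leq\E\sum_i\big[|\nabla J_i|^2-J_i^2h^{(i)}\big].
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $a>0$. Consider first classical particles with $T>0$. Keeping only the configurations with exactly one particle in $B_r$ gives
\begin{equation}
e^{-(F_{N+1}-F_N)/T}\geq\E\Big[J^2\int_{B_r}e^{-h/T}\Big]\geq\|\chi\|_\infty^{-2}\,\E\big[J^2e^{-\chi^2*h(0)/T}\big].
\end{equation}
Integrating out one particle gives
\begin{equation}
\E\sum_iJ_i^2e^{h^{(i)}/T}\leq|B_2|\,e^{-(F_{N-1}-F_N)/T}.
\end{equation}
Both claims follow from Jensen's inequality. For $T=0$ they follow directly from minimality.

For quantum particles, write $\Gamma_{N,\ell}=\sum_k\pi_k|\psi_k\rangle\langle\psi_k|$ with $H_N\psi_k=E_k\psi_k$. Let $A$ be a contraction into a Hilbert space carrying a Hamiltonian $H'$ of free energy $F'$. Put
\begin{equation}
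a=\sum_k\pi_k\|A\psi_k\|^2,\qquad D=\sum_k\pi_k\langle A\psi_k,(H'-E_k)A\psi_k\rangle .
\end{equation}
Jensen's inequality, applied to the spectral measures of $H'$ and to the sum over $k$, gives
\begin{equation}
e^{-F'/T}\geq\sum_k\langle A\psi_k,e^{-H'/T}A\psi_k\rangle\geq e^{-F_N/T}\,a\,e^{-D/(aT)} .
\end{equation}
Thus $a(F'-F_N+T\log a)\leq D$. For $T=0$ this is the Rayleigh--Ritz principle.

For item 1, let $H'=H_{N+1}$. Let $A\psi$ be obtained from $J\psi$ by creating a particle in the orbital $\chi$, with a fixed spin. The $N+1$ terms of the symmetrized or antisymmetrized product have disjoint supports. Hence $\|A\psi\|=\|J\psi\|$, and there are no exchange terms. The localization identity $\langle J\psi_k,(H_N-E_k)J\psi_k\rangle=\int|\nabla J|^2|\psi_k|^2$ shows that $D$ is the right side of \eqref{insert} plus $a\int|\nabla\chi|^2$.

For item 2, let $A\psi=\sqrt NJ_1\psi$. We view it in the tensor product of $L^2(B_2;\mathbf C^q)$ with the $(N-1)$-particle space. Let $H'=-\Delta_{B_2}+H_{N-1}$, with Dirichlet conditions, so that $F'\geq F_{N-1}-C$. As quadratic forms, $H'=H_N-h^{(1)}$. Testing the eigenvalue equation against $\sum_iJ_i^2\psi_k$ shows that $D$ is the right side of \eqref{delete}.
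\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
\leavevmode

\step{1}{The lower tail of the potential}
In this step we allow any density $0\leq\rho\leq\rho_1$. Fix $r\leq1$ so small that $\lambda_r\geq2\rho_1$ on $B_{2r}$. Let
\begin{equation}
u=h_r(0),\qquad\mu_N=F_{N+1}-F_N,\qquad Q(t)=\PP(u\leq\mu_N-t).
\end{equation}
Let $G$ equal $1$ below $\mu_N-t-1$, equal $0$ above $\mu_N-t$, and be affine in between. Fix a smooth $0\leq\psi\leq1$ that vanishes on $B_r$ and equals $1$ outside $B_{2r}$. We apply \eqref{insert} with a fixed $\chi$ and with $J=G(u)\prod_i\psi(x_i)$.

Lemma \ref{maxprinciple}, applied to $-G^2$, gives $\E[G(u)^2X(B_{2r})]\leq\frac12\E G(u)^2$. Hence
\begin{equation}
a\geq\E\big[G(u)^2(1-X(B_{2r}))\big]\geq\tfrac12Q(t+1).
\end{equation}
Since $\chi$ is radial, $|\chi^2*g-k_r|\leq C(1+|x|)^{-s-2}$. Therefore
\begin{equation}
\chi^2*h(0)-u=(\chi^2*g-k_r)*(X-\rho)(0)\leq C(1+Z).
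\end{equation}
By \eqref{gradh}, $|\nabla J|^2\leq CZ\one_{u\leq\mu_N-t}$. By \eqref{gradh} and Lemma \ref{maxprinciple} again, $\E[Z\one_{u\leq\mu_N-t}]\leq CQ(t)$. So \eqref{insert} becomes
\begin{equation}
a\,(t-C+T\log a)\leq CQ(t).
\end{equation}
For large $t$, either $a\leq e^{-t/(2T_0)}$ or $a\leq CQ(t)/t$. Thus $Q(t+1)\leq\frac12Q(t)+2e^{-t/(2T_0)}$ for $t\geq C$, and
\begin{equation}\label{lowertail}
\PP\big(h_r(0)\leq\mu_N-t\big)\leq Ce^{-ct}\qquad\text{for }t\geq0 .
\end{equation}
Since $\E h_r(0)=0$, this implies $\mu_N\leq C$.

\step{2}{Proof of \eqref{basic}}
Summing the last bound over the particle number gives $F_N\leq CN$. By \eqref{stability} and Lemma \ref{entropy}, $W\geq-C\ell^d$ and $TS\leq\frac12K+C\ell^d$. Since $F_N=K+W-TS$, the second bound in \eqref{basic} follows. Now use the $(N-1)$-particle marginal as a trial state. By item 3 of Lemma \ref{entropy},
\begin{equation}
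F_{N-1}\leq\frac{N-1}N(K-TS)+\frac{N-2}NW=F_N-\frac{F_N+W}N\leq F_N+C .
\end{equation}
This completes the proof of \eqref{basic}.

By \eqref{minorant}, \eqref{lowertail} and $|\mu_N|\leq C$, the negative part $h_-(x)$ has bounded moments of every order. By Minkowski's inequality, so does
\begin{equation}
Y=\lambda_1*(h_-)(0).
\end{equation}

\step{3}{The upper tail near a particle}
From now on let $u=h_1(0)$ and $U=\lambda_1*|h|(0)=u+2Y$. For $|x|\leq2$, the kernels $\lambda_1(x-\cdot)$ and $\lambda_1$ are comparable. Hence
\begin{equation}\label{harnack}
h_1(x)\geq cU-CY\qquad\text{for }|x|\leq2 .
\end{equation}
Moreover $h_1-h_2=(k_1-k_2)*(X-\rho)$, with $k_1-k_2\geq c(1+|x|)^{-s-2}$. Since $|h_1(0)|+|h_2(0)|\leq CU$, we get
\begin{equation}\label{count}
X(B_2)\leq CZ\leq C(1+U).
\end{equation}
Let $\widetilde Q(t)=\PP(u\geq t,\ X(B_1)\geq1)$. We show by induction on the integer $k\geq0$ that
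\begin{equation}\label{uppertail}
\widetilde Q(t)\leq C_kt^{-k/2}.
\end{equation}
The case $k=0$ is trivial, and it is enough to consider large $t$.

Let $0\leq G\leq1$ equal $1$ on $[t,2t]$ and vanish outside $[t/2,4t]$, with $|G'|\leq2/t$. Fix $\psi\in C_c^\infty(B_2)$ with $0\leq\psi\leq1$, $\psi=1$ on $B_1$ and $|\nabla\psi|^2\leq C\psi$. We apply \eqref{delete} with
\begin{equation}
J_i=G(u)\frac{\psi(x_i)}{\sqrt{1+M}},\qquad M=\sum_j\psi(x_j)^2 .
\end{equation}
Then $a\geq\frac12\PP(t\leq u\leq2t,\ X(B_1)\geq1)$. The map $z\mapsto z/\sqrt{1+|z|^2}$ on $\R^N$ has a derivative of norm at most $(1+|z|^2)^{-1/2}$. Also $\sum_j|\nabla\psi(x_j)|^2\leq C\sqrt{MX(B_2)}$, by the Cauchy--Schwarz inequality. With \eqref{gradh} and \eqref{count}, we obtain
\begin{equation}\label{imserror}
\sum_i|\nabla J_i|^2\leq C\Big(\frac{1+U}{t^2}+\sqrt{1+U}\Big)\one_{\mathcal A},\qquad\mathcal A=\Big\{\frac t2\leq u\leq4t,\ X(B_2)\geq1\Big\}.
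\end{equation}

Choose $c_1,c_2>0$ so that \eqref{harnack} gives $h_1\geq c_2t$ on $\overline{B_2}$ on the event $\mathcal A\cap\{Y\leq c_1t\}$. On that event, \eqref{imserror} is at most $C\sqrt t$. By \eqref{minorant}, we also have $h^{(i)}\geq c_2t-C$ for every $x_i\in B_2$. Covering $B_2$ by finitely many unit balls centered in $\overline{B_2}$, and using translation invariance, we see that the event has probability at most $C\widetilde Q(c_2t)$.

On $\mathcal A\cap\{Y>c_1t\}$, \eqref{imserror} is at most $CY$, and $h^{(i)}\geq-CY$ for $x_i\in B_2$. The expectation of $Y$ over this event decays faster than any power of $t$.

By \eqref{basic} and the induction hypothesis, \eqref{delete} now gives
\begin{equation}
a\,(c_2t-C+T\log a)\leq C_k\,t^{(1-k)/2}.
\end{equation}
So either $a\leq e^{-ct}$ or $a\leq C_kt^{-(k+1)/2}$. Summing over $t,2t,4t,\dots$ proves \eqref{uppertail} for $k+1$. Since $U\leq u_++2Y$, we conclude that
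\begin{equation}\label{third}
\E\big[(1+U)^3\,\one_{X(B_1)\geq1}\big]\leq C .
\end{equation}

\step{4}{Proof of \eqref{pairs} and \eqref{infrared}}
By \eqref{count} and \eqref{third}, $\E X(B_1)^2\leq C$. The Cauchy--Schwarz inequality then gives $|\nu|(B(x,1))\leq C$ for all $x$. This controls the part of \eqref{pairs} outside $B_1$. The part inside $B_1$ is controlled by \eqref{stability} and \eqref{basic}.

Let $\eta$ be a smooth radial probability density supported in $B_1$. Then $\widehat\eta\geq\frac12$ on $B_1$. Applying \eqref{spectral} to $\eta(x)e^{i\xi\cdot x}$ gives the second bound in \eqref{infrared}.

Finally let $V=\eta*h(0)$. By Step 2, $\E V_-^2\leq C$. We have $|V|\leq CU$ and $\eta*X(0)\leq C(1+U)\one_{X(B_1)\geq1}$. So Lemma \ref{maxprinciple} and \eqref{third} give
\begin{equation}
\rho\,\E V_+^2\leq\E\big[V_+^2\,\eta*X(0)\big]\leq C .
\end{equation}
Since $\E V^2=c_s^2\int|\widehat\eta(\xi)|^2|\xi|^{-2\alpha}d\Sigma(\xi)$, this proves the first bound in \eqref{infrared}.
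\end{proof}

\end{document}
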